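\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\negl}{O(N^{-\infty})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The one-component plasma with ideal dielectric walls]{Universal finite-size corrections for the one-component plasma with ideal dielectric walls}
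\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional one-component plasma at inverse temperature $\beta=2$ in a container with ideal dielectric (Neumann) walls. The container can be any smooth domain or polygon, and it may have holes. As the number $N$ of particles grows, we expand the logarithm of the partition function up to $o(1)$. The coefficient of $\log N$ is $-\chi/12$, where $\chi$ is the Euler characteristic, corrected by the Cardy--Peschel corner terms. For smooth containers the constant term is half the logarithm of the determinant of the Neumann Laplacian, plus a number that depends only on $\chi$. This proves for Neumann walls the prediction of Jancovici, Manificat, Pisani and T\'ellez, which had been checked in the disk. We also obtain the local statistics in the bulk and the density profile at the wall. The proofs represent the plasma as a mixture of Pfaffian processes on the Schottky double of the container.
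\end{abstract}

\maketitle

\section{Introduction and main results}

The one-component plasma with ideal dielectric walls, at inverse temperature $\beta=2$, consists of $N$ points in a bounded domain $\Omega\subset\C$ with joint law
\begin{equation}\label{Gibbs}
d\bP_N=\frac{1}{N!\,Z_N(\Omega)}\exp\Big(-\sum_{j\neq l}G(z_j,z_l)-\sum_{j=1}^N R(z_j)\Big)\prod_{j=1}^N dA(z_j),
\end{equation}
where $dA(z):=d^2z/\pi$. We scale $\Omega$ so that $A(\Omega)=1$. The interaction $G$ is the Neumann function of $\Omega$, and $R$ is its regular part on the diagonal:
\begin{equation}\label{Neumann}
\begin{gathered}
G(z,w)=-\log|z-w|+h(z,w),\qquad R(z):=h(z,z),\\
\Delta_z h=2\ \text{ in }\Omega,\qquad \pa_\nu G=0\ \text{ on }\pa\Omega,\qquad \int_\Omega G(z,w)\,dA(z)=0 .
\end{gathered}
\end{equation}
Here $\Delta=\pa_x^2+\pa_y^2$ and $\nu$ is the outward normal. Thus \eqref{Gibbs} describes unit charges in a uniform neutralising background, surrounded by a medium of dielectric constant $0$. In the unit disk $\D$ the Boltzmann factor is
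\begin{equation}\label{disk Boltzmann}
e^{3N^2/4}\prod_{j<l}|z_j-z_l|^2|1-z_j\bar z_l|^2\prod_{j=1}^N(1-|z_j|^2)e^{-N|z_j|^2}.
\end{equation}
Each charge is repelled by the mirror images of all charges, as in the symplectic Ginibre ensemble. The model \eqref{disk Boltzmann} is Pfaffian and was solved by Smith \cite{Smith}, whose solution uses the rotational symmetry.

By a \emph{container} we mean a domain bounded by $g+1$ disjoint Jordan curves, which are $C^\infty$ except at finitely many corners $b_j$. Near $b_j$, the domain is required to coincide with a sector of opening $\theta_j\in(0,2\pi)$. All smooth domains and all polygons, with or without holes, are containers. We write $\chi=1-g$ for the Euler characteristic, $|\pa\Omega|$ for the perimeter, and $\kk$ for the curvature of $\pa\Omega$, with $\kk=1$ on $\pa\D$. We obtain two kinds of results for an arbitrary container.

\begin{enumerate}[label=(\roman*)]
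\item \textbf{(Scaling limits)} Away from the wall, the correlation functions are Ginibre determinants, up to an error smaller than any power of $N$. At the wall, the density has a universal profile, with a first correction that is linear in the curvature. See Theorem~\ref{thm:local}.
\smallskip
\item \textbf{(Free energy)} Theorem~\ref{thm:free} expands $\log Z_N(\Omega)$ up to $o(1)$. The terms that follow the surface tension are those of the Gaussian free field with Neumann boundary conditions, with the opposite sign.
\end{enumerate}

\subsection{Scaling limits}
A planar Pfaffian process with a mirror is expected to look determinantal far from the mirror. This was shown from explicit kernels for the symplectic Ginibre ensemble in \cite{AKMP}, and for its almost-circular induced version in \cite{BC}. No explicit kernel is available in a general container. Let $\rho_k$ be the $k$-point correlation function of \eqref{Gibbs} with respect to $dA$, let $d(z):=\operatorname{dist}(z,\pa\Omega)$, and put
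\begin{equation}\label{P0}
E(\xi):=\operatorname{erf}(\xi/\sqrt2),\qquad
P_0(y):=\frac1{\sqrt{2\pi}}\int_0^\infty\frac{e^{-(2y-\xi)^2/2}-e^{-(2y+\xi)^2/2}}{E(\xi)}\,d\xi .
\end{equation}

\begin{thm}\label{thm:local}
Let $\Omega$ be a container.
\begin{itemize}
\item[(a)] \textbf{\textup{Away from the wall.}} Let $k\ge1$ be fixed. Suppose that $s\ge N^{-1/2}\log N$ and that the disk $\D(b,3s)$ lies in $\Omega$. Then, uniformly for $z_1,\dots,z_k\in\D(b,s)$,
\[
\rho_k(z_1,\dots,z_k)=\det\Big[Ne^{N(z_j\bar z_l-|z_j|^2/2-|z_l|^2/2)}\Big]_{j,l=1}^k+\negl .
\]
\item[(b)] \textbf{\textup{Near the wall.}} There is a continuous, exponentially decaying function $P_1$, independent of $\Omega$, such that
\[
\rho_1(z)=NP_0(y)+\sqrt N\,\kk\,P_1(y)+O(\log^CN),\qquad y:=\sqrt N\,d(z),
\]
uniformly for $z$ with $y\le\log N$ at distance at least $N^{-1/4}$ from the corners. Here $\kk$ is evaluated at the boundary point nearest to $z$.
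\end{itemize}
\end{thm}

\subsection{Free energy}
Cardy and Peschel \cite{CP} predicted that the free energy of a critical planar system contains a logarithmic term fixed by the central charge, the Euler characteristic and the corner angles. Jancovici, Manificat and Pisani \cite{JMP} proposed that a conducting Coulomb system has the logarithmic term of the Gaussian free field, with the opposite sign. Jancovici and T\'ellez \cite{JT} argued more precisely that, apart from local contributions, its partition function is the inverse of that of the free field. The analogy is complete only for conformally invariant boundary conditions, and the Neumann case was taken up in \cite{JS,Tellez}. Jancovici and \v{S}amaj \cite{JS} treated the two-component plasma in a strip. T\'ellez \cite{Tellez} extracted the term $-\frac1{12}\log N$ from Smith's formula for $Z_N(\D)$. To our knowledge, the disk is the only bounded planar container in which the prediction had been checked for \eqref{Gibbs}. A close relative of $Z_N$ is a basic object in the work of Armstrong and Serfaty \cite{AS}, who estimate it in cubes at every temperature, with an error of roughly surface order.

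More is known for gases without image charges. Byun, Hedenmalm, Wennman and Yoo \cite{BHWY} recently proved the expansion conjectured in \cite{JMP,ZW} for determinantal gases in real-analytic potentials with a connected regular droplet. Closed surfaces are treated in \cite{SY,Bourgoin}, and a corner term for a gas without background was found in \cite{JV}. For Pfaffian gases, the expansion was obtained in \cite{BKS} under rotational symmetry.

Let $\det\Delta_\Omega$ be the zeta-regularised product of the non-zero Neumann eigenvalues of $-\Delta$ in $\Omega$, and put
\begin{equation}\label{tau a}
\tau:=\frac1{2\pi}\int_0^\infty\log E(\xi)\,d\xi,\qquad
\mathfrak a(\Omega):=\frac1{12\pi}\int_{\pa\Omega}\kk\,ds+\sum_j\frac{\pi^2-\theta_j^2}{24\pi\theta_j}
=\frac\chi6+\sum_j\frac{(\pi-\theta_j)^2}{24\pi\theta_j}.
\end{equation}
The last equality is the Gauss--Bonnet formula.

\begin{thm}\label{thm:free}
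Let $\Omega$ be a container with $A(\Omega)=1$.
\begin{itemize}
\item[(a)] \textbf{\textup{Expansion of the free energy.}} There is a constant $\mathcal C(\Omega)$ such that, as $N\to\infty$,
\[
\log Z_N(\Omega)=\frac N2\log\frac{2\pi}{N}+\tau\,|\pa\Omega|\sqrt N-\frac{\mathfrak a(\Omega)}2\log N+\mathcal C(\Omega)+O\Big(\frac{\log^CN}{\sqrt N}\Big).
\]
\item[(b)] \textbf{\textup{The constant term.}} There are numbers $c_0,c_1,\dots$ such that, for every smooth container with $g$ holes,
\[
\mathcal C(\Omega)=\tfrac12\log\det\Delta_\Omega+c_g .
\]
\item[(c)] \textbf{\textup{Simply connected containers.}} If $\Omega$ is smooth and $f:\D\to\Omega$ is a conformal bijection, then
\[
\mathcal C(\Omega)=\zeta'(-1)+\frac{\log2}2+\frac16\int_0^\infty\xi^3\,\frac{1-E(\xi)}{E(\xi)}\,d\xi-\frac1{24}\int_\D\Big|\frac{f''}{f'}\Big|^2dA-\frac16\log|f'(0)|,
\]
where $\zeta$ is the Riemann zeta function.
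\end{itemize}
\end{thm}

\begin{remark}\textbf{Matching with the free field.}
At fixed density the plasma fills $\Omega_N:=\sqrt N\,\Omega$, and the Neumann free field in $\Omega_N$ has partition function $(\det\Delta_{\Omega_N}/A(\Omega_N))^{-1/2}$. For smooth $\Omega$, scaling the eigenvalues gives
\[
\frac12\log\frac{\det\Delta_{\Omega_N}}{A(\Omega_N)}=-\frac\chi{12}\log N+\frac12\log\det\Delta_\Omega .
\]
Hence (a) and (b) are the prediction of \cite{JMP,JT,Tellez} for the model \eqref{Gibbs}. With corners, the logarithmic term is that of \cite{CP} at central charge $-1$. For instance, it equals $-\frac18\log N$ for every rectangle.
\end{remark}

\begin{remark}\textbf{Scope.}
We do not evaluate the shape-independent numbers $c_g$ for $g\ge1$. When there are corners, we prove that $\mathcal C(\Omega)$ exists but do not identify it. The method is specific to $\beta=2$.
\end{remark}

\subsection{Outline}
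In Section~\ref{sec:Pf} we write \eqref{Gibbs} as a mixture of Pfaffian processes by averaging a theta function over a real torus in the Jacobian of the double. On closed surfaces, an average over the whole Jacobian is used in \cite{Bourgoin}. The kernel of each process is the inverse of a skew form, so it lacks the extremal property of Bergman kernels. Our substitute is Proposition~\ref{prop:apriori}, which bounds this inverse by a power of $N$. With it, approximate kernels can be corrected by $\dbar$-estimates, as is done for Bergman kernels in \cite{BBS}. This gives Theorem~\ref{thm:local} in Section~\ref{sec:local}.

Theorem~\ref{thm:free} is proved in Section~\ref{sec:free}. We pass from $N$ to $N+1$ by switching on a point charge, which reduces the problem to an integral over the boundary layer. A Ward identity (cf.\ \cite{ZW,AHM}) determines the contribution of the corners, so no scaling limit is needed there. The residue that appears is the one computed in \cite{CP}. The constant term is found by deforming the container. Deformation arguments are used for determinantal gases in \cite{BYY,BHWY}. The disk is treated in Appendix~\ref{app:disk}.

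\subsection{Notation}
We assume $0\in\Omega$. For $c\in[0,1]$ and a bounded real function $H$, let $\bP$ be the probability measure obtained by multiplying the Boltzmann factor in \eqref{Gibbs} by
\begin{equation}\label{extended}
\exp\Big(\sum_{j=1}^N\big(H(z_j)-2c\,G(z_j,0)\big)-c^2R(0)\Big).
\end{equation}
From now on $\E$, $\rho_k$ and $\rho:=\rho_1$ refer to $\bP$. When $H=0$, its partition function is written $Z_{N,c}$. We set
\[
n:=N+c,\qquad r:=n^{-1/2}\log n,\qquad \Omega_r:=\{z:\D(z,r/2)\subset\Omega\setminus\{0\}\}.
\]
A quantity is \emph{negligible}, or $\negl$, if it is $O(N^{-M})$ for every $M$. Throughout, $N$ is large and $C$ is a constant that may change from line to line. Constants may depend on $\Omega$ and on a bound for $|H|$, but not on $N$, $c$, or the divisor $D$ introduced below. The symbols $\pa,\dbar$ are the Wirtinger derivatives.

\section{Pfaffian structure and localisation of the kernel}\label{sec:Pf}

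\noindent\textbf{The Schottky double.}
For each boundary curve, compose $e^{i\zeta}$ with a Riemann map onto the side of the curve that contains $\Omega$. This gives a conformal map $z=\psi(\zeta)$ from a thin cylinder $\{0<\im\zeta<\delta\}/2\pi\mathbb Z$ onto a collar of the curve in $\Omega$. It is smooth up to the real axis, with $\psi'\ne0$, except at the preimages $x_j$ of the corners. There, by reflection,
\begin{equation}\label{corner chart}
\psi(\zeta)=b_j+e^{i\gamma_j}\varpi_j(\zeta)^{\alpha_j},\qquad \alpha_j:=\theta_j/\pi,
\end{equation}
where $\varpi_j$ is holomorphic near $x_j$, is real on $\R$, and has a simple zero at $x_j$.

These charts, extended across $\R$, define the double $X\supset\overline\Omega$. It is a compact Riemann surface of genus $g$, with an antiholomorphic involution $\sigma$ whose fixed set is $\pa\Omega$. Fix a smooth $\sigma$-invariant conformal metric on $X$, with area measure $\mu_0$ of mass $1$. On $\overline\Omega$, each of the Euclidean distance and the distance of $X$ is bounded by a constant times a positive power of the other.

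Let $\mu$ be the $\sigma$-invariant probability measure equal to $\frac12dA$ on $\Omega$. By \eqref{corner chart}, $d\mu/d\mu_0\in L^q$ for some $q>1$. We regard Laplacians on $X$ as measures. Let $\cG$ be the Green function with $\Delta_x\cG(x,x')=2\pi(\mu-\delta_{x'})$ and $\int\cG\,d\mu=0$. In any chart, $\cG(\zeta,\zeta')+\log|\zeta-\zeta'|$ is continuous, and
\begin{equation}\label{G double}
G(z,w)=\cG(z,w)+\cG(z,\sigma w),\qquad |G(z,w)|\le C\big(1+\big|\log|z-w|\big|\big).
\end{equation}
In particular $R(z)=\cG(z,\sigma z)+\cR(z)$, where $\cR(z):=\lim_{w\to z}(\cG(z,w)+\log|z-w|)$.

Let $\mathfrak b:=\frac i2\sum\omega_l\wedge\bar\omega_l$, the sum being over an orthonormal basis of holomorphic differentials. This measure has mass $g$. We use two classical facts \cite{Arakelov,Faltings,Fay}.
\begin{itemize}
\item[(F1)] The norm $\|\vartheta\|$ of the theta function is a continuous function on divisor classes of degree $g-1$, which vanishes exactly on the effective classes. If $D'$ is effective of degree $g$ and $h^0(D')=1$, then $\Delta_x\log\|\vartheta\|(D'-x)=2\pi(\delta_{D'}-\mathfrak b)$.
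\item[(F2)] The function $\cR$, formed in any chart, satisfies $\Delta\cR=4\pi(\mu-\mathfrak b)$.
\end{itemize}
For $\mu=\mathfrak b/g$, (F2) is the curvature formula for the Arakelov metric. It extends to any $\mu$, because changing $\mu$ adds a term $f(x)+f(x')$ to $\cG$. For $g=0$ take $\|\vartheta\|=1$ and $\mathfrak b=0$. We also fix a continuous $\sigma$-invariant solution of $\Delta\Lambda=2\pi(\mathfrak b-g\mu)$.

\medskip\noindent\textbf{Real sections.}
Call a function $f$ on $X$ \emph{real} if $f\circ\sigma=\bar f$. Call a divisor \emph{odd} if it is $\sigma$-invariant and has odd degree on each of the $g+1$ boundary curves. For an odd divisor $D$ of degree $2N+g-1$, let $V=V_D$ be the real vector space of real meromorphic functions with $(f)+D\ge0$. These are sections of the line bundle $\mathcal O(D)$, on which we use the continuous norm $|f|_D:=|f|e^{-\cG(\cdot,D)}$.

\begin{lem}\label{lem:odd}
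If $f\in V\setminus\{0\}$, then $(f)+D$ has a point on each boundary curve and at most $N-1$ points in $\Omega$. Moreover $\dim V=2N$.
\end{lem}

\begin{proof}
On a boundary curve $f$ is real-valued and changes sign an even number of times. So the effective divisor $(f)+D$ is odd. At least $g+1$ of its points lie on $\pa\Omega$, and the others, at most $2N-2$ in number, come in conjugate pairs. Hence evaluation at $N$ distinct points of $\Omega\setminus\operatorname{supp}D$ embeds $V$ in $\C^N$. The Riemann--Roch theorem gives $\dim V=h^0(D)\ge2N$.
\end{proof}

On $\Omega$ define
\begin{equation}\label{Q def}
\begin{gathered}
Q:=2\cG(\cdot,D)+2\Lambda+\cR+2c\,G(\cdot,0)-H,\\
\omega(f,f'):=\im\int_\Omega\bar ff'e^{-Q}dA,\qquad \|f\|^2:=\int_\Omega|f|^2e^{-Q}dA .
\end{gathered}
\end{equation}
By (F2),
\begin{equation}\label{Lap Q}
\Delta(Q+H)=4n-4\pi\delta_D-4\pi c\,\delta_0\qquad\text{in }\Omega .
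\end{equation}
In any boundary chart $z=\psi(\zeta)$, the function $Q^\flat:=Q+H-\log|\psi'|$ extends evenly across $\R$, and
\begin{equation}\label{Q flat}
\Delta Q^\flat=8\pi n\mu-4\pi\delta_D\ \text{ across }\R,\qquad e^{-Q}dA(z)=e^{H-Q^\flat}|\psi'|\,dA(\zeta).
\end{equation}
Also $|f|^2e^{-Q}=|f|_D^2\,\mathsf w$, where $\mathsf w\asymp1/|\psi'|$ in the collars and $\mathsf w\asymp|z|^{2c}$ elsewhere. Locally we may change gauge, that is, divide all sections by a meromorphic function $e$ and replace $e^{-Q}$ by $|e|^2e^{-Q}$. This removes the singularities at the points of $D$.

\begin{prop}\label{prop:mixture}
Let $f_1,\dots,f_{2N}$ be a basis of $V_D$. There is a probability measure $\bP^D$ on $\Omega^N$ proportional to
\begin{equation}\label{PD}
\det\big[\re f_i(z_j),\ \im f_i(z_j)\big]_{1\le i\le2N,\ 1\le j\le N}\ \prod_{j=1}^Ne^{-Q(z_j)}dA(z_j),
\end{equation}
and $\bP$ is an average of the measures $\bP^D$ over odd divisors of degree $2N+g-1$.
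\end{prop}

\begin{proof}
By Lemma~\ref{lem:odd}, the determinant does not vanish on the connected set of $N$-tuples of distinct points of $\Omega\setminus\operatorname{supp}D$. So it has constant sign, and $\bP^D$ exists.

Next we recall the bosonisation identity (cf.\ \cite{Faltings}): for $x_1,\dots,x_{2N}\in X$,
\begin{equation}\label{boson}
\big|\det[f_i(x_j)]\big|\prod_je^{-\cG(x_j,D)-\Lambda(x_j)}=C_D\,\|\vartheta\|\Big(D-\sum_jx_j\Big)\prod_{i<j}e^{-\cG(x_i,x_j)} .
\end{equation}
To check it, fix $x_2,\dots,x_{2N}$ so that the determinant does not vanish identically in $x_1$. Its divisor is then $x_2+\dots+x_{2N}+D'-D$, with $D'$ as in (F1). The logarithms of the two sides of \eqref{boson} have the same Laplacian in $x_1$, namely
\[
2\pi\big(\delta_{x_2}+\dots+\delta_{x_{2N}}+\delta_{D'}-(2N-1)\mu-\mathfrak b\big).
\]
So their ratio does not depend on $x_1$, and by symmetry it is constant.

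Take $(x_j)=(z_1,\sigma z_1,\dots,z_N,\sigma z_N)$. By \eqref{G double} and \eqref{Q def},
\[
d\bP^D\ \propto\ \|\vartheta\|\Big(D-\sum_j(z_j+\sigma z_j)\Big)\,d\bP .
\]
The classes of odd divisors of degree $2N+g-1$ form a coset $\mathcal P$ of the group $\mathcal T$ of classes of $\sigma$-invariant divisors that have degree $0$, and even degree on each boundary curve. By Lemma~\ref{lem:odd}, $\mathcal P$ is the image of the set of effective odd divisors of this degree. That set is compact, because points can reach $\pa\Omega$ only in conjugate pairs. So $\mathcal P$ carries a $\mathcal T$-invariant probability measure. Moving the $z_j$ changes $\sum(z_j+\sigma z_j)$ by an element of $\mathcal T$. The average of the theta factor over $\mathcal P$ is therefore independent of the $z_j$, which proves the claim.
\end{proof}

By de Bruijn's formula \cite{dB}, the total mass of \eqref{PD} is $N!\operatorname{Pf}[\omega(f_i,f_l)]$, so $\omega$ is non-degenerate on $V$. For $z\in\Omega$ and $a\in\C$, define $\kappa_{z,a}\in V$ by
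\begin{equation}\label{kappa def}
\omega(\kappa_{z,a},f)=\im\big(\bar af(z)\big)e^{-Q(z)/2}\qquad\text{for all }f\in V .
\end{equation}
Let $\cK(w,z)$ be the real-linear map $a\mapsto\kappa_{z,a}(w)e^{-Q(w)/2}$ of $\C=\R^2$.

\begin{lem}\label{lem:corr}
The truncated $k$-point function of $\bP^D$ is
\begin{equation}\label{Ursell}
\frac{(-1)^{k-1}}2\sum\tr\big(\cK(z_1,z_{i_2})\cK(z_{i_2},z_{i_3})\cdots\cK(z_{i_k},z_1)\big),
\end{equation}
summed over the orderings $(i_2,\dots,i_k)$ of $\{2,\dots,k\}$. In particular,
\begin{equation}\label{rho12}
a\,\rho^D(z)=\kappa_{z,a}(z)e^{-Q(z)/2},\qquad
\rho_2^D(z,w)-\rho^D(z)\rho^D(w)=-\im\big(\overline{\kappa_{z,1}(w)}\,\kappa_{z,i}(w)\big)e^{-Q(w)} .
\end{equation}
\end{lem}

\begin{proof}
For a small bounded real function $t$, put $T_tf:=\int t(z)\,\kappa_{z,f(z)e^{-Q(z)/2}}\,dA(z)$. Then $\omega(T_tf,f')=\im\int t\bar ff'e^{-Q}dA$. De Bruijn's formula gives
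\[
\log\E^D\prod_j\big(1+t(z_j)\big)=\tfrac12\tr\log(1+T_t),
\]
and expanding in $t$ yields \eqref{Ursell}. Applying the antisymmetry of $\omega$ to $\kappa_{z,a}$ and $\kappa_{w,a'}$ shows that $\cK(z,w)$ is the adjugate of the $2\times2$ matrix $\cK(w,z)$. Hence $\cK(z,z)$ is scalar and $\cK(z,w)\cK(w,z)=\det\cK(w,z)$. This gives \eqref{rho12}.
\end{proof}

\noindent\textbf{Inverting the skew form.}
We first record a mean value inequality. If $C_0$ is large and $f$ is a holomorphic section on a disk $\mathcal B\subset X$ with centre $x$ and radius at most $N^{-C_0}$, then
\begin{equation}\label{submean}
|f|_D^2(x)\le\frac C{\mu_0(\mathcal B)}\int_{\mathcal B}|f|_D^2\,d\mu_0 .
\end{equation}
Indeed $\Delta\log|f|_D^2\ge-CN\mu$, and the logarithmic potential of $N\mu|_{\mathcal B}$ is bounded on $\mathcal B$ by H\"older's inequality.

Now let $f\in V$, and apply \eqref{submean} with radius $N^{-C_0}$ at a point where $|f|_D$ is maximal. It shows that $|f|_D\ge C^{-1}\max|f|_D$ on a fixed proportion of $\mathcal B$. This stays true after we remove the points whose distance to $\pa\Omega\cup\{0,\sigma0\}$ is less than a small multiple of the radius. Since $|f|_D$ is $\sigma$-invariant and $\mathsf w$ is integrable, we get, for a suitable $C_1$,
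\begin{equation}\label{norms}
N^{-C}\max_X|f|_D^2\le\int_{\Omega'}|f|^2e^{-Q}dA\le\|f\|^2\le C\max_X|f|_D^2,\qquad\Omega':=\{d(z)>N^{-C_1}\}.
\end{equation}

\begin{prop}\label{prop:apriori}
For each $f\in V$ there is $f'\in V\setminus\{0\}$ with $\omega(f,f')\ge N^{-C}\|f\|\,\|f'\|$.
\end{prop}

\begin{proof}
Let $f\neq0$. Choose points $a_0,\dots,a_g$ of $(f)+D$, one on each boundary curve. By Lemma~\ref{lem:odd} with $N=1$, the space $V_{a_0+\dots+a_g}$ has a basis $1,F$, and $F$ takes no real value in $\Omega$. (This is the classical Bieberbach map onto a half-plane.) We normalise it by $F(0)=i$, so that $\im F>0$ in $\Omega$.

Every point of $\Omega'$ lies within hyperbolic distance $C\log N$ of $0$ in $\Omega$. By the Schwarz--Pick lemma,
\[
N^{-C}\le\im F\le|F|\le N^C\qquad\text{on }\Omega',
\]
whatever the points $a_l$ are. The poles of $F$ are cancelled by zeros of the section $f$, so $f':=Ff$ belongs to $V$. By \eqref{norms},
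\[
\omega(f,Ff)=\int_\Omega\im F\,|f|^2e^{-Q}dA\ge N^{-C}\|f\|^2,\qquad
\|Ff\|^2\le N^C\int_{\Omega'}|Ff|^2e^{-Q}dA\le N^{C}\|f\|^2 .\qedhere
\]
\end{proof}

\begin{lem}[Localisation]\label{lem:loc}
Let $\kappa$ be a smooth real section of $\mathcal O(D)$ that vanishes within distance $1/N$ of the corners. Suppose that $|\dbar\kappa|_D\le\mathcal E$ on $X$ and that
\[
\big|\omega(\kappa,f)-\im(\bar af(z))e^{-Q(z)/2}\big|\le\mathcal E\|f\|\qquad\text{for all }f\in V .
\]
Then $\|\kappa_{z,a}-\kappa\|\le N^C\mathcal E$. Moreover $|\kappa_{z,a}-\kappa|_D\le N^C\mathcal E$ at all points of $\Omega$ at distance at least $1/N$ from the support of $\dbar\kappa$.
\end{lem}

\begin{proof}
Give $K_X^{-1}$ a continuous metric with Chern current $\mu_0+(1-2g)\mu$. It does not depend on $N$ or $D$. Then $\mathcal O(D)\otimes K_X^{-1}$ has Chern current $\mu_0+(2N-g)\mu\ge\mu_0$. H\"ormander's estimate for singular metrics \cite{Demailly} gives a section $f_0$ with
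\[
\dbar f_0=\dbar\kappa,\qquad\int_X|f_0|_D^2\,d\mu_0\le C\mathcal E^2 .
\]
Averaging with $\overline{f_0\circ\sigma}$ makes $f_0$ real. By \eqref{submean}, $|f_0|_D\le N^C\mathcal E$ at distance at least $1/(2N)$ from the support of $\dbar\kappa$. This includes the points within $1/(2N)$ of a corner. At all other points $\mathsf w\,dA\le N^C\mu_0$. Hence $\|f_0\|\le N^C\mathcal E$.

The element $f_1:=\kappa-f_0-\kappa_{z,a}$ of $V$ therefore satisfies $|\omega(f_1,f)|\le N^C\mathcal E\|f\|$ for all $f\in V$. Proposition~\ref{prop:apriori} and \eqref{norms} give $\|f_1\|+\max|f_1|_D\le N^C\mathcal E$.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

We prove both parts for the extended model \eqref{extended}, as this is needed later. Each estimate is first obtained for $\bP^D$, uniformly in $D$, and then averaged using Proposition~\ref{prop:mixture}.

\subsection{Proof of Theorem~\ref{thm:local} (a)}\label{sub:bulk}
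Let $s\ge r/6$, and let $H$ be harmonic in $\D(b,3s)\subset\Omega$. If $c\neq0$, assume that $b=0$ or $0\notin\D(b,3s)$. Put $c':=c$ if $b=0$ and $c':=0$ otherwise. By \eqref{Lap Q}, there is a gauge on this disk in which
\[
e^{-Q(w)}=|w-b|^{2c'}e^{-n|w-b|^2}.
\]
Let $K(w,z)=\sum_je_j(w)\overline{e_j(z)}$ be the Bergman kernel of the disk for this weight, where $e_j$ is the normalised monomial of degree $j$. With $t=n|w-b|^2$ and $T=ns^2\ge\frac1{36}\log^2n$,
\[
|e_j(w)|^2e^{-Q(w)}=n\,t^{j+c'}e^{-t}\Big/\int_0^{9T}x^{j+c'}e^{-x}dx .
\]
This is at most $Cn(j+1)$ on the whole disk. Restricting the integral to $[2T,2T+1]$ shows that it is at most $Cne^{-j/6}$ if $j\ge2T$ and $t\le T$, and at most $Cne^{-T/2}$ if $j\le2T$ and $t\ge4T$. Hence $K(w,z)e^{-(Q(w)+Q(z))/2}$ is negligible for $|z-b|\le s$ and $|w-b|\ge2s$.

Let $\eta$ be a cut-off function equal to $1$ on $\D(b,2s)$ and supported in $\D(b,5s/2)$. For $|z-b|\le s$, extend $\kappa:=a\,\eta\,K(\cdot,z)e^{-Q(z)/2}$ to a real section on $X$ by reflection. By the reproducing property of $K$, Lemma~\ref{lem:loc} applies with negligible $\mathcal E$. Thus
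\begin{equation}\label{bulk kernel}
\kappa_{z,a}\,e^{-Q/2}=a\,\eta\,K(\cdot,z)\,e^{-(Q+Q(z))/2}+\negl,
\end{equation}
both in $L^2(\Omega)$ and uniformly on $\D(b,s)$.

For $z,w\in\D(b,s)$, the map $\cK(w,z)$ is therefore, up to a negligible error, multiplication by the weighted Bergman kernel. The sum \eqref{Ursell} then becomes the truncated correlation function of the determinantal process with this kernel. If $c'=0$, the same bounds on $e_j$ allow us to replace $K(w,z)$ by $ne^{n(w-b)(\bar z-\bar b)}$. This proves part (a). \qed

\medskip
The following consequences will be used in Section~\ref{sec:free}. Fix $s_0>0$ with $\D(0,3s_0)\subset\Omega\cap\D$.

\begin{lem}\label{lem:bulk}
\textup{(i)} If $z\in\Omega_r$ and $H$ is harmonic in $\D(z,r/2)$, then $\rho(z)=n+\negl$ and
\[
\int_\Omega\big|\rho_2(z,w)-\rho(z)\rho(w)+n^2e^{-n|z-w|^2}\big|\,\frac{dA(w)}{|z-w|}=\negl .
\]
\textup{(ii)} If $H=0$, the densities $\rho$ of the containers $\Omega$ and $\D$ differ by $\negl$ on $\D(0,s_0)$.
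\end{lem}

\begin{proof}
For (i), take $b=z$ and $s=r/6$ in \eqref{bulk kernel}, and use \eqref{rho12}. Since $\rho^D=n+\negl$ on $\D(z,s)$ and $\int\rho^D\,dA=N$, the function $\rho_2^D(z,w)-n\rho^D(w)+n^2e^{-n|z-w|^2}$ satisfies the stated bound. This expression is affine in $\bP^D$, so it can be averaged over $D$. For (ii), take $b=0$ and $s=s_0$, and note that $K$ does not depend on the container.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local} (b)}
Let $H=0$ and $\epsilon:=n^{-1/2}$. Let $z$ satisfy $d(z)\le r$ and lie at distance at least $n^{-1/4}$ from the corners. We show that, for all $c\in[0,1]$,
\begin{equation}\label{wall}
\rho(z)/n=P_0(d(z)/\epsilon)+\epsilon\,\kk\,P_1(d(z)/\epsilon)+O(\epsilon^2\log^Cn).
\end{equation}

\noindent\emph{Step 1: the local weight.}
Let $b$ be the boundary point nearest to $z$. Choose a boundary chart with
\[
\psi(0)=b,\qquad|\psi'(0)|=1,\qquad\psi''(0)/\psi'(0)=i\kk .
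\]
On the straight pieces near the corners we take $\psi$ affine. Elsewhere we compose the collar map with a real M\"obius map. In both cases $\psi$ is a chart for $|\zeta|<n^{-1/3}$, with uniformly bounded derivatives. Write $\zeta=x+iy$. Then $|\psi'|=1-\kk y+O(|\zeta|^2)$.

There is a function $q$ on $y\ge0$, with uniformly bounded derivatives, such that
\[
\Delta q=4|\psi'|^2,\qquad\pa_yq|_{y=0}=0,\qquad q=2y^2-\tfrac43\kk y^3+O(|\zeta|^4).
\]
In the affine case take $q=2y^2$. Otherwise take $2G(\psi(\zeta),0)$ minus a harmonic polynomial that is even in $y$. By \eqref{Q flat}, $Q^\flat-nq(x,|y|)=\log|e|^2$ for a real meromorphic function $e$ with divisor $-D$. We pass to the corresponding gauge and replace $\zeta$ by $\epsilon\zeta$.

Put $L:=n^{1/12}$. Elements of $V$ are now holomorphic functions on $|\zeta|<3L$ that are real on $\R$. After a constant is absorbed into the gauge, the measure $e^{-Q}dA(z)$ becomes $\mathsf v(\zeta)e^{-2y^2}dA(\zeta)$. Here, for every fixed $M$,
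\begin{equation}\label{weight exp}
\mathsf v(\zeta)=|\psi'(\epsilon\zeta)|\,e^{2y^2-nq(\epsilon\zeta)}=\sum_{m=0}^M\epsilon^mp_m(x,y)+O(n^{-M/4}).
\end{equation}
The $p_m$ are real polynomials of degree at most $3m$ with bounded coefficients. We have $p_0=1$ and $p_1=\kk(\frac43y^3-y)$. The point $z$ has coordinate $\zeta_0=x_0+iy_0$, where
\begin{equation}\label{zeta0}
\zeta_0=i\Big(\frac{d(z)}\epsilon+\frac{\kk\,d(z)^2}{2\epsilon}\Big)+O(\epsilon^2\log^3n).
\end{equation}

\noindent\emph{Step 2: solution in the half-plane.}
Let $\mathcal F$ be the space of entire functions in $L^2(\C,e^{-2y^2}dA)$ that are real on $\R$. The Bargmann transform
\[
f(\zeta)=\int_\R e^{i\xi\zeta-\xi^2/4}\hat f(\xi)\,d\xi
\]
identifies $\mathcal F$ with the space of $\hat f\in L^2(\R)$ satisfying $\hat f(-\xi)=\overline{\hat f(\xi)}$. If $\hat f$ is a Schwartz function, then $|f|e^{-y^2}$ decays faster than any power of $|\zeta|$, with bounds controlled by the Schwartz seminorms \cite{Bargmann}.

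Let $p$ be a real polynomial and let $\hat\kappa$ be a Schwartz function with this symmetry. Plancherel's formula in $x$ gives
\[
\im\int_{y>0}\bar\kappa f\,p\,e^{-2y^2}dA=\int_\R\overline{\mathcal L_p\hat\kappa}\;\hat f\,d\xi,\qquad f\in\mathcal F .
\]
Here $\mathcal L_p$ is a differential operator in $\xi$ that preserves the symmetry. Its coefficients are integrals over $y>0$ of polynomials times $e^{-2(y\pm\xi/2)^2}$, so they and their derivatives grow at most polynomially. If $p$ depends only on $y$, then $\mathcal L_p$ is a multiplication operator. In particular $\mathcal L_1=-i\sqrt{\pi/2}\,E(\xi)$. Similarly, for $t\in\R$,
\[
e^{-y_0^2}\im\big(\overline{(1+it)}f(\zeta_0)\big)=\int_\R\overline{(-i\mathsf s-t\mathsf c)}\,\hat f\,d\xi,
\qquad
\begin{aligned}
\mathsf s&:=e^{-i\xi x_0-y_0^2-\xi^2/4}\sinh(\xi y_0),\\
\mathsf c&:=e^{-i\xi x_0-y_0^2-\xi^2/4}\cosh(\xi y_0).
\end{aligned}
\]
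We solve recursively
\begin{equation}\label{recursion}
\mathcal L_1\hat\kappa_0=-i\mathsf s,\qquad
\mathcal L_1\hat\kappa_m=-t_m\mathsf c-\sum_{j=1}^m\mathcal L_{p_j}\hat\kappa_{m-j}\quad(m\ge1).
\end{equation}
The only obstruction is the simple zero of $E$ at $\xi=0$. We have $\mathsf s(0)=0$ and $\mathsf c(0)=e^{-y_0^2}$. So there is a unique real $t_m$ for which the right-hand side vanishes at $0$.

To bound the solutions, consider the class of functions, depending on $\zeta_0$, with two properties. Each Schwartz seminorm is bounded by a power of $1+y_0$. Each derivative at $\xi=0$ is bounded by $e^{-y_0^2}$ times a power of $1+y_0$. This class contains $\mathsf s$ and $\mathsf c$. It is preserved by the operators $\mathcal L_{p_j}$, and by division by $E$ of functions that vanish at $0$. By induction, every $\hat\kappa_m$ belongs to it and $t_m=O((1+y_0)^{C_m})$. Recall that $y_0=O(\log n)$. Put
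\[
\kappa:=\sum_{m=0}^M\epsilon^m\kappa_m,\qquad a:=1+i\sum_{m=1}^M\epsilon^mt_m .
\]
Let $\eta$ be a radial cut-off function equal to $1$ for $|\zeta|\le L$ and to $0$ for $|\zeta|\ge2L$. By \eqref{weight exp}, \eqref{recursion} and the rapid decay of $|\kappa|e^{-y^2}$,
\begin{equation}\label{approx repr}
\im\int_{y>0}\eta\bar\kappa f\,\mathsf v\,e^{-2y^2}dA=e^{-y_0^2}\im\big(\bar af(\zeta_0)\big)+O(n^{1-M/4})\|f\|_{\mathcal F},\qquad f\in\mathcal F .
\end{equation}

\noindent\emph{Step 3: conclusion.}
Let $f\in V$, and let $\tilde f\in\mathcal F$ be the Bergman projection of $f\mathbf 1_{|\zeta|<3L}$. Then $\|\tilde f\|_{\mathcal F}\le C\|f\|$. The projection has kernel $e^{-(\zeta-\bar\zeta')^2/2}$, whose weighted modulus is $e^{-|\zeta-\zeta'|^2/2}$. By the mean value property on disks of radius $L$,
\[
|\tilde f-f|e^{-y^2}\le Ce^{-L^2/2}\|f\|\qquad\text{for }|\zeta|\le2L .
\]
So \eqref{approx repr} also holds for $f\in V$, with $\|f\|$ in place of $\|f\|_{\mathcal F}$.

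In our gauge $e^{-Q(z)}=J^2e^{-2y_0^2}$, where $J^2:=n\,\mathsf v(\zeta_0)/|\psi'(\epsilon\zeta_0)|^2$. Hence Lemma~\ref{lem:loc} applies to $J\eta\kappa$ with $\mathcal E=O(N^{C-M/4})$, where $C$ does not depend on $M$. For $M$ large enough, \eqref{rho12} gives
\[
\frac{\rho^D(z)}n=\frac{\mathsf v(\zeta_0)}{|\psi'(\epsilon\zeta_0)|^2}\,\frac{e^{-y_0^2}\kappa(\zeta_0)}{a}+O(\epsilon^2).
\]
Since $\hat\kappa_0=\sqrt{2/\pi}\,\mathsf s/E$, we have $e^{-y_0^2}\kappa_0(\zeta_0)=P_0(y_0)$. Since $\mathcal L_{p_1}$ is $\kk$ times a fixed multiplication operator, both $t_1$ and $\kappa_1(\zeta_0)$ are $\kk$ times universal smooth functions of $y_0$. Expanding in $\epsilon$ and substituting \eqref{zeta0} gives \eqref{wall}.

Finally, take a container that has both a straight and a curved piece of boundary, and compare \eqref{wall} with Lemma~\ref{lem:bulk} (i) at $d(z)=r$. As $n$ runs through all large real numbers, we obtain
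\begin{equation}\label{P decay}
P_0(y)-1=O(y^Ce^{-y}),\qquad P_1(y)=O(y^Ce^{-y/2}),\qquad y\to\infty .
\end{equation}
This completes the proof. \qed

\section{Proof of Theorem~\ref{thm:free}: the free energy}\label{sec:free}

Define the electric potential and its mean by
\[
\Phi(z):=\sum_{j=1}^NG(z,z_j)+c\,G(z,0),\qquad U:=\E\Phi .
\]
Then $\int U\,dA=0$, $\int|U|\,dA=O(N)$ by \eqref{G double}, and $\Delta U=2(n-\rho)-2\pi c\,\delta_0$. By \eqref{Neumann},
\begin{equation}\label{weak Poisson}
\int_\Omega U\Delta f\,dA=-2\int_\Omega f(\rho-n)\,dA\qquad\text{if }f\in C^2(\overline\Omega),\ \pa_\nu f=0,\ f(0)=0 .
\end{equation}

\subsection{Screening}
We first derive two sum rules from the Born--Green--Yvon equation, in the spirit of \cite{Martin}.

\begin{lem}\label{lem:screen}
Let $H=0$, and let $\mathcal O$ be a compact subset of $\Omega\setminus\{0\}$.
\begin{itemize}
\item[(i)] There is a constant $U_0$ such that $u:=U-U_0$ is negligible on $\Omega_r$. Moreover $\int|u|\,dA=O(N)$, and $\pa U$ is negligible on $\mathcal O$.
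\item[(ii)] Let $z\in\mathcal O$, and let $f$ be bounded on $\Omega$ and harmonic in a disk of fixed radius about $z$. Then
\[
\Cov\Big(\pa\Phi(z),\sum_jf(z_j)\Big)=\tfrac12\pa f(z)+\negl\sup|f| .
\]
\end{itemize}
The covariance is understood to be complex bilinear.
\end{lem}

\begin{proof}
For the moment allow any $H$ as in Lemma~\ref{lem:bulk} (i). Differentiating the integral that defines $\rho$ gives
\[
\pa\rho(z)=-\rho(z)\,\pa(2U+R-H)(z)-2\int_\Omega\pa_zG(z,w)\big(\rho_2(z,w)-\rho(z)\rho(w)\big)dA(w).
\]
By \eqref{G double} and interior gradient estimates, $|\pa_zG(z,w)|\le N^C/|z-w|$ and $|\pa R(z)|\le N^C$ for $z\in\Omega_r$. So we may replace the truncated function by $-n^2e^{-n|z-w|^2}$. Now $\pa_zG=-\frac1{2(z-w)}+\pa_zh$. The first term integrates to zero by symmetry. The second is harmonic in $w$ and equals $\frac12\pa R(z)$ at $w=z$. The terms containing $\pa R$ therefore cancel, and
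\begin{equation}\label{BGY}
\pa(\log\rho+2U-H)(z)=\negl .
\end{equation}

Take $H=0$. Any two points of $\Omega_r$ are joined within $\Omega_r$ by a path of bounded length, and $\log\rho=\log n+\negl$ there. So $U$ is constant on $\Omega_r$ up to a negligible error. The constant is $O(N)$ because $\int|U|\,dA=O(N)$. Since $u$ and $\Delta u$ are negligible near $\mathcal O$, so is $\pa u$. This proves (i).

For (ii) we may take $f$ real with $|f|\le1$. Put $H=tf$ with $|t|\le1$. The same argument, applied to $2U-H$ in a disk about $z$, shows that
\[
m(t):=\E_t\,\pa\Phi(z)=\tfrac t2\pa f(z)+\negl
\]
uniformly in $t$. The covariance in question is $m'(0)$. The second derivative $m''(t)$ is a third cumulant, and is bounded by $CN^2\E_t|\pa\Phi(z)|\le N^C$. Taylor's formula at $t=N^{-M}$, with $M$ arbitrary, gives (ii).
\end{proof}

From now on $H=0$. For a real function $\varphi$ that vanishes near $0$, set
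\[
I(\varphi):=\int_\Omega\varphi\,(\rho-n+4nu)\,dA .
\]
Up to a negligible error, only the boundary layer $d(z)\le r$ contributes.

\begin{lem}\label{lem:layer}
There are absolute constants $\tau_1,\tau_2$ with the following property. If $\varphi\in C^{12}(\overline\Omega)$ vanishes near $0$, and vanishes to order $12$ at each corner, then
\[
I(\varphi)=\int_{\pa\Omega}\big(\tau\sqrt n\,\varphi+\tau_1\kk\varphi+\tau_2\pa_\nu\varphi\big)ds+O(n^{-1/2}\log^Cn).
\]
\end{lem}

\begin{proof}
Cut $\varphi$ off so that it vanishes within $3n^{-1/4}$ of the corners. Its $C^{12}$ norm stays bounded, and it changes by $O(n^{-3})$ uniformly. Since $\int|u|\,dA=O(n)$, both sides change by $O(n^{-1})$.

Use normal coordinates $(s,d)$ near $\pa\Omega$, in which $dA=\frac1\pi(1-\kk d)\,ds\,dd$. Solving order by order in $d$, we find
\[
f=\sum_{j=2}^7f_j(s)d^j,\qquad f_2=\tfrac12\varphi,\qquad f_3=\tfrac16(\kk\varphi-\pa_\nu\varphi),
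\]
such that $\Delta f=\varphi+O(d^6)$. Cut $f$ off at $d\asymp n^{-1/3}$. Since $u$ is negligible on $\Omega_r$,
\[
n\int_\Omega(\Delta f-\varphi)u\,dA=O(n^2r^6)=O(n^{-1}\log^6n).
\]
By \eqref{weak Poisson} and Lemma~\ref{lem:bulk} (i),
\[
I(\varphi)=\int_{d\le r}(\varphi-8nf)(\rho-n)\,dA+O(n^{-1}\log^6n).
\]
At $d=\epsilon y\le r$, with $\varphi$ and $\pa_\nu\varphi$ evaluated on the boundary on the right-hand side,
\[
\varphi-8nf=(1-4y^2)\varphi-\epsilon\Big(y\,\pa_\nu\varphi+\tfrac43y^3(\kk\varphi-\pa_\nu\varphi)\Big)+O(\epsilon^2\log^Cn).
\]
We insert \eqref{wall}, and use \eqref{P decay} to extend the $y$-integrals to infinity. This gives the stated form, with leading coefficient $\frac1\pi\int_0^\infty(1-4y^2)(P_0(y)-1)\,dy$.

It remains to show that this coefficient is $\tau$. Let $\mathsf g$ be the standard normal density and put $x=2y$. Then
\[
P_0(y)-1=\int_0^\infty\Big[\frac{\mathsf g(x-\xi)-\mathsf g(x+\xi)}{E(\xi)}-\mathsf g(x-\xi)-\mathsf g(x+\xi)\Big]d\xi .
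\]
As a function of $x>0$, the bracket has integral $0$ and second moment $\xi E'(\xi)/E(\xi)$. The coefficient therefore equals $-\frac1{2\pi}\int_0^\infty\xi E'/E\,d\xi$, which is $\tau$ after an integration by parts.
\end{proof}

\subsection{Variation of the container}
Let $\Theta_t:\Omega\to\Omega_t$ be diffeomorphisms depending smoothly on $t$, with $\Theta_0=\mathrm{id}$ and $A(\Omega_t)=1$. We assume that $\Theta_t$ is the identity near $0$, that it is holomorphic near $\pa\Omega$, and that $\pa_t\log|\Theta_t'|$ is bounded there. Put
\[
v:=\pa_t\Theta_t|_{t=0},\qquad\varphi:=\re\pa v,\qquad S(z):=\pa_z\pa_wh(z,w)\big|_{w=z}.
\]
Then $\dbar v$ has compact support in $\Omega\setminus\{0\}$, and $\int\varphi\,dA=0$. The function $S$ is holomorphic in $\Omega$.

\begin{prop}\label{prop:var}
We have
\[
\frac d{dt}\log Z_{N,c}(\Omega_t)\Big|_{t=0}=I(\varphi)-2\re\int_\Omega S\,\dbar v\,dA+\negl .
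\]
\end{prop}

\begin{proof}
We pull everything back to $\Omega$. To first order in $t$, the area element is multiplied by $1+2t\varphi$, and the Dirichlet integral $\int|\nabla f|^2d^2z$ of a real function changes by $-8t\re\int\dbar v\,(\pa f)^2d^2z$. Differentiating the inverse of the Dirichlet form gives Schiffer's interior variation formula
\begin{gather*}
\frac d{dt}G_{\Omega_t}(\Theta_tz,\Theta_tw)\Big|_{t=0}=B(z,w)-2\int_\Omega\big(G(z,\xi)+G(w,\xi)\big)\varphi(\xi)\,dA(\xi),\\
B(z,w):=4\re\int_\Omega\dbar v(\xi)\,\pa_\xi G(\xi,z)\,\pa_\xi G(\xi,w)\,dA(\xi).
\end{gather*}
The most singular part of $B$ is $-\re\frac{v_0(z)-v_0(w)}{z-w}$, where $v_0$ is the Cauchy transform of $\dbar v$. Hence $B$ is bounded. Define $B(z,z)$ by a principal value. It equals the average over directions of the limit of $B(z,w)$ as $w\to z$. Consequently $R_{\Omega_t}(\Theta_tz)$ has derivative $B(z,z)+\varphi(z)-4\int G(z,\cdot)\varphi\,dA$.

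The same formulas hold at nearby $t$, with uniform bounds, so we may differentiate under the integral sign. With $\mathsf q:=\sum_j\delta_{z_j}+c\,\delta_0$, we obtain
\[
\frac d{dt}\log Z_{N,c}(\Omega_t)\Big|_{t=0}=\int_\Omega\varphi\,(\rho+4nU)\,dA-\E\iint B\,d\mathsf q\,d\mathsf q .
\]
The first term is $I(\varphi)$, because $\int\varphi\,dA=0$. Let $\Gamma$ be the covariance measure of $\mathsf q$. Then
\[
\E\iint B\,d\mathsf q\,d\mathsf q=4\re\int\dbar v\,(\pa U)^2dA+\iint B\,d\Gamma,
\]
and the first term on the right is negligible by Lemma~\ref{lem:screen} (i).

To treat the second, write $\pa_\xi G(\xi,z)=s_\xi(z)+f_\xi(z)$, where
\[
s_\xi(z):=-\frac{\eta(|\xi-z|)}{2(\xi-z)}
\]
and $\eta$ is a fixed cut-off function with small support, equal to $1$ near $0$. Splitting the first factor of $B$ in this way gives $B=B_1+B_2$, with both terms bounded.

The kernel $B_1$ vanishes unless $z$ lies in a compact subset of $\Omega\setminus\{0\}$. By Lemma~\ref{lem:bulk} (i), in $\iint B_1\,d\Gamma$ we may replace $\Gamma$ by the Ginibre covariance
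\[
n\,dA(z)\big(\delta_z(dw)-ne^{-n|z-w|^2}dA(w)\big).
\]
Up to a negligible error, this measure annihilates the harmonic function $w\mapsto\pa_\xi h(\xi,w)$. The remaining integrand $s_\xi(z)/(\xi-w)$ is multiplied by $e^{-2i\theta}$ under a rotation by $\theta$ about $\xi$, while the measure and the principal value are invariant. So $\iint B_1\,d\Gamma$ is negligible.

The function $f_\xi$ is bounded and equals $\pa_\xi h(\xi,\cdot)$ near $\xi$. Lemma~\ref{lem:screen} (ii) gives
\[
\iint B_2\,d\Gamma=4\re\int\dbar v(\xi)\Cov\Big(\pa\Phi(\xi),\sum_jf_\xi(z_j)\Big)dA(\xi)=2\re\int S\,\dbar v\,dA+\negl .\qedhere
\]
\end{proof}

Near each boundary curve, $\varphi$ is the real part of the single-valued holomorphic function $v'$. In all our applications $v'$ is $C^1$ up to the boundary, so the Cauchy--Riemann equations give
\begin{equation}\label{no flux}
\int_{\pa\Omega}\pa_\nu\varphi\,ds=0 .
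\end{equation}

\subsection{The Ward identity and the corners}
Fix a smooth function $\eta_0$ that vanishes near $0$, with $1-\eta_0$ compactly supported in $\D(0,s_0)$.

\begin{lem}\label{lem:corner}
We have $\tau_1=-\frac1{12\pi}$, and
\[
I(\eta_0)=\tau\,|\pa\Omega|\sqrt n-\mathfrak a(\Omega)+O(n^{-1/2}\log^Cn).
\]
\end{lem}

\begin{proof}
In each collar let $v=Y(\zeta)\psi'(\zeta)$, where $Y$ is a real trigonometric polynomial that vanishes at the points $x_j$. Cut $v$ off smoothly in the interior. By \eqref{corner chart}, $v'=Y'+Y\psi''/\psi'$ is bounded. The flow of $v$ preserves $\Omega$, so Proposition~\ref{prop:var} gives
\begin{equation}\label{Ward0}
I(\varphi)=2\re\int_\Omega S\,\dbar v\,dA+\negl=\frac1\pi\sum\im\int_{\im\zeta=\delta'}Y\,S(\psi)\,\psi'^2\,d\zeta+\negl .
\end{equation}
Here we used Stokes' formula, $\delta'>0$ is small, and the sum is over the boundary curves.

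By \eqref{G double}, in a boundary chart $G=-\log|\zeta-\zeta'|-\log|\zeta-\bar\zeta'|+\tilde h(\zeta,\zeta')$. The function $\tilde h$ is invariant under conjugation of either variable, and $\Delta_\zeta\tilde h$ does not depend on $\zeta'$. It follows that
\[
S(\psi)\,\psi'^2=\tfrac1{12}\{\psi,\zeta\}+S_0(\zeta),
\]
where $\{\psi,\zeta\}$ is the Schwarzian derivative and $S_0=\pa_\zeta\pa_{\zeta'}\tilde h|_{\zeta'=\zeta}$. The function $S_0$ is holomorphic across $\R$ and real on $\R$, so it does not contribute to \eqref{Ward0}.

On $\R$, away from the points $x_j$, we have $\psi''/\psi'=\pa_x\log|\psi'|+i\kk|\psi'|$. Therefore
\[
\im\{\psi,\zeta\}=|\psi'|\,\pa_x\kk,\qquad\varphi\,ds=d\big(Y|\psi'|\big).
\]
In particular $\int_{\pa\Omega}\varphi\,ds=0$. Near $x_j$, by \eqref{corner chart}, the function $Y\{\psi,\zeta\}$ is meromorphic and real on $\R$. It has at most a simple pole, with residue $\frac12(1-\alpha_j^2)Y'(x_j)$. We push the contour down to $\R$, passing above the poles, and integrate by parts. This gives
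\begin{equation}\label{Ward}
I(\varphi)=-\frac1{12\pi}\int_{\pa\Omega}\kk\varphi\,ds-\sum_j\frac{1-\alpha_j^2}{24}\,Y'(x_j)+\negl .
\end{equation}

First let $\Omega$ be a non-circular ellipse. Since $\kk$ is not constant, $Y$ can be chosen with $\int\kk\varphi\,ds\ne0$. Comparing \eqref{Ward} with Lemma~\ref{lem:layer} and \eqref{no flux} gives $\tau_1=-\frac1{12\pi}$.

Now let $\Omega$ be any container. Near $b_j$, the dilation field $z-b_j$ corresponds to $Y=\varpi_j/(\alpha_j\varpi_j')$. Choose $Y$ to agree with this function to high order at each $x_j$. Then $Y'(x_j)=1/\alpha_j$. Moreover $v'-1$ is a holomorphic function of $\varpi_j$ with a zero of high order. So Lemma~\ref{lem:layer} applies to $\eta_0-\varphi$, and gives
\[
I(\eta_0-\varphi)=\tau\,|\pa\Omega|\sqrt n-\frac1{12\pi}\int_{\pa\Omega}\kk\,(1-\varphi)\,ds+O(n^{-1/2}\log^Cn).
\]
Adding \eqref{Ward} proves the lemma, since $\frac{1-\alpha_j^2}{24\alpha_j}=\frac{\pi^2-\theta_j^2}{24\pi\theta_j}$.
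\end{proof}

\subsection{Proof of Theorem~\ref{thm:free} (a)}
We have $Z_{N,0}=Z_N$. The ratio $Z_{N,1}/Z_{N+1}$ is the density of $\bP_{N+1}$ at $0$, which equals $N+1+\negl$ by Theorem~\ref{thm:local} (a). By \eqref{extended},
\[
\pa_c\log Z_{N,c}=-2\lim_{z\to0}\big(U(z)+c\log|z|\big).
\]
Since $\int U\,dA=0$, we have $U_0=-\int u\,dA$. Hence
\[
\pa_c\log Z_{N,c}=2\int_\Omega\eta_0u\,dA+\Big[2\int_\Omega(1-\eta_0)u\,dA-2\lim_{z\to0}\big(u(z)+c\log|z|\big)\Big].
\]
On $\D(0,s_0)$, the function $u$ solves $\Delta u=2(n-\rho)-2\pi c\,\delta_0$ with negligible boundary values. By Lemma~\ref{lem:bulk} (ii), the bracket is the same for $\Omega$ and for $\D$, up to a negligible error.

By \eqref{weak Poisson}, $\int\eta_0(\rho-n)\,dA=-\frac12\int u\,\Delta\eta_0\,dA$ is negligible. So the first term equals $I(\eta_0)/(2n)+\negl$. Put $\mathcal D_N:=\log Z_N(\Omega)-\log Z_N(\D)$. We integrate over $c\in[0,1]$ and apply Lemma~\ref{lem:corner} to both containers. This gives
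\[
\mathcal D_{N+1}-\mathcal D_N=\int_N^{N+1}\frac{\tau(|\pa\Omega|-2\pi)\sqrt n-\big(\mathfrak a(\Omega)-\frac16\big)}{2n}\,dn+O(N^{-3/2}\log^CN).
\]
The errors are summable, and therefore
\[
\mathcal D_N=\tau(|\pa\Omega|-2\pi)\sqrt N-\tfrac12\big(\mathfrak a(\Omega)-\tfrac16\big)\log N+\mathrm{const}+O(N^{-1/2}\log^CN).
\]
Adding the expansion of $\log Z_N(\D)$ from Lemma~\ref{lem:disk} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:free} (b) and (c)}
Any two smooth containers with $g$ holes are joined by a smooth family $\Omega_t$ of smooth containers. After scaling and translating, we may assume that $A(\Omega_t)=1$ and $0\in\Omega_t$. Fix a value of the parameter, say $t=0$. The collar maps $\psi_t$ can be chosen smooth in $t$. For small $t$, define $\Theta_t:=\psi_t\circ\psi_0^{-1}$ near the boundary, and interpolate with the identity in the interior. Then $\frac d{dt}|\pa\Omega_t|=\int\varphi\,ds$. Proposition~\ref{prop:var} with $c=0$, Lemmas~\ref{lem:layer} and \ref{lem:corner}, and \eqref{no flux} give
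\begin{equation}\label{dZ}
\frac d{dt}\Big(\log Z_N(\Omega_t)-\tau\,|\pa\Omega_t|\sqrt N\Big)=-2\re\int_\Omega S\,\dbar v\,dA-\frac1{12\pi}\int_{\pa\Omega}\kk\varphi\,ds+o(1).
\end{equation}
The error is uniform along the family. Indeed, our constants depend on the container only through bounds on the collar maps and on the continuous data $\cG+\log|\zeta-\zeta'|$ and $\Lambda$ of the double, and these bounds are uniform in a compact smooth family.

We compare \eqref{dZ} with the variation of the determinant. Let $\lambda_j$ be the non-zero Neumann eigenvalues, with real eigenfunctions $e_j$ orthonormal for $d^2z$. The variations of the Dirichlet integral and of the area element give the first-order perturbations
\[
\dot\lambda_j=-8\re\int_\Omega\dbar v\,(\pa e_j)^2d^2z-2\lambda_j\int_\Omega\varphi\,e_j^2\,d^2z .
\]
By Duhamel's formula, $\frac d{dt}\log\det\Delta_{\Omega_t}$ is the value at $s=0$ of the analytic continuation of $\sum_j\dot\lambda_j\lambda_j^{-1-s}$. We evaluate the two parts in turn.

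Let $p_T(z,w)$ be the Neumann heat kernel. Then
\[
\sum_j\lambda_j^{-1-s}(\pa e_j(z))^2=\frac1{\Gamma(1+s)}\int_0^\infty T^s\,\pa_z\pa_wp_T(z,w)\big|_{w=z}\,dT .
\]
On the support of $\dbar v$, the kernel $p_T$ differs from the free heat kernel by $O(T^\infty)$ as $T\to0$, together with its derivatives. For the free kernel, $\pa_z\pa_w$ vanishes on the diagonal. So the integral is entire in $s$, and its value at $s=0$ is $S(z)/(2\pi)$.

Since $\int\varphi\,dA=0$, the value at $s=0$ of $\sum_j\lambda_j^{-s}\int\varphi e_j^2\,d^2z$ is the constant term in the expansion of $\int\varphi(z)p_T(z,z)\,d^2z$ as $T\to0$. By \cite{BG}, this term is $\frac1{12\pi}\int\kk\varphi\,ds$ plus a multiple of $\int\pa_\nu\varphi\,ds$, and the latter vanishes by \eqref{no flux}. Altogether,
\begin{equation}\label{ddet}
\frac12\frac d{dt}\log\det\Delta_{\Omega_t}=-2\re\int_\Omega S\,\dbar v\,dA-\frac1{12\pi}\int_{\pa\Omega}\kk\varphi\,ds .
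\end{equation}
We integrate \eqref{dZ} and \eqref{ddet} along the family and let $N\to\infty$. By part (a), $\mathcal C(\Omega_t)-\frac12\log\det\Delta_{\Omega_t}$ does not depend on $t$. This proves (b).

The derivation of \eqref{ddet} did not require $v$ to vanish near $0$. For $g=0$ we may therefore transport by the Riemann maps $f_t:\D\to\Omega_t$, so that $\dbar v=0$. Put $\ell_t:=\log|f_t'|$. On the unit circle, $\varphi=\pa_t\ell_t$ and $\kk\,ds=(1+\pa_\nu\ell_t)\,d\theta$. Then \eqref{ddet} becomes the Polyakov--Alvarez formula \cite{Alvarez},
\[
\frac12\frac d{dt}\log\det\Delta_{\Omega_t}=-\frac d{dt}\Big(\frac16\ell_t(0)+\frac1{24}\int_\D|\nabla\ell_t|^2dA\Big).
\]
Since $|\nabla\ell_t|=|f_t''/f_t'|$, part (c) follows from (b) and Lemma~\ref{lem:disk}. \qed

\appendix
\section{The partition function of the disk}\label{app:disk}

The following expansion was obtained up to $O(1)$ in \cite{Tellez}.

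\begin{lem}\label{lem:disk}
As $N\to\infty$,
\begin{align*}
\log Z_N(\D)&=\frac N2\log\frac{2\pi}N+2\pi\tau\sqrt N-\frac{\log N}{12}\\
&\quad+\zeta'(-1)+\frac{\log2}2+\frac16\int_0^\infty\xi^3\,\frac{1-E(\xi)}{E(\xi)}\,d\xi+O\Big(\frac{\log^CN}{\sqrt N}\Big).
\end{align*}
\end{lem}

\begin{proof}
Up to sign, the polynomial part of \eqref{disk Boltzmann} is $\det[z_j^l,\ \bar z_j^{\,2N-1-l}]_{0\le l<2N,\,1\le j\le N}$. De Bruijn's formula gives Smith's product \cite{Smith}, \cite[Eq.~(3.33)]{Tellez}:
\[
Z_N(\D)=e^{3N^2/4}\prod_{l=0}^{N-1}\int_0^1\big(t^l-t^{2N-1-l}\big)e^{-Nt}dt=e^{3N^2/4}\prod_{l=0}^{N-1}\frac{l!}{N^{l+1}}\,J(\xi_l).
\]
Here $\xi_l:=(N-\frac12-l)/\sqrt N$ and, after the substitution $t=e^{-s/\sqrt N}$,
\[
J(\xi)=\frac{\int_0^\infty2\sinh(\xi s)W(s)\,ds}{\int_\R e^{\xi s}W(s)\,ds},\qquad
W(s):=\exp\Big(N-Ne^{-s/\sqrt N}-\frac{(N+\frac12)s}{\sqrt N}\Big).
\]
By the asymptotics of the Barnes $G$-function, the factors other than $J$ contribute
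\[
\frac N2\log\frac{2\pi}N-\frac{\log N}{12}+\zeta'(-1)+O(N^{-1})
\]
to $\log Z_N(\D)$.

Let $\mathsf g$ be the standard normal density. For $|s|\le\log^2N$,
\[
\frac{W(s)}{\sqrt{2\pi}}=\Big(\mathsf g(s)-\frac{\mathsf g'''(s)}{6\sqrt N}\Big)\big(1+O(N^{-1}\log^CN)\big).
\]
Since $\log W$ is concave, larger $|s|$ contribute a negligible fraction of both integrals when $0<\xi\le\log N$. Three integrations by parts then give, uniformly for such $\xi$,
\[
J(\xi)=\frac{E(\xi)+\xi^3/(6\sqrt N)}{1+\xi^3/(6\sqrt N)}\big(1+O(N^{-1}\log^CN)\big).
\]
Hence
\[
\log J(\xi)=\log E(\xi)+\frac{\xi^3}{6\sqrt N}\,\frac{1-E(\xi)}{E(\xi)}+O(N^{-1}\log^CN).
\]
For $\xi_l\ge\log N$ we have $0\le1-J(\xi_l)\le\int_\R W\,ds\big/\int_0^\infty e^{s\log N}W\,ds$, which is negligible.

The points $\xi_l$ are the nodes of the midpoint rule with mesh $N^{-1/2}$. So the second term of $\log J$ sums to the integral in the statement, within the stated error. For the first term, the function $\log E(\xi)+\frac12\log(1+\xi^{-2})$ is smooth on $[0,\infty)$, and it is integrable together with its second derivative. Its midpoint sum thus equals $\sqrt N$ times its integral, up to $O(N^{-1/2})$. Finally,
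\[
\prod_{m\ge0}\Big(1+\frac N{(m+\frac12)^2}\Big)=\cosh(\pi\sqrt N),\qquad\int_0^\infty\log(1+\xi^{-2})\,d\xi=\pi .
\]
Therefore $\sum_l\log E(\xi_l)=2\pi\tau\sqrt N+\frac12\log2+O(N^{-1/2})$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKMP} G.~Akemann, M.~Kieburg, A.~Mielke and T.~Prosen, Universal signature from integrability to chaos in dissipative open quantum systems, \emph{Phys. Rev. Lett.} 123 (2019), 254101.

\bibitem{Alvarez} O.~Alvarez, Theory of strings with boundaries: fluctuations, topology and quantum geometry, \emph{Nuclear Phys. B} 216 (1983), 125--184.

\bibitem{AHM} Y.~Ameur, H.~Hedenmalm and N.~Makarov, Random normal matrices and Ward identities, \emph{Ann. Probab.} 43 (2015), 1157--1201.

\bibitem{Arakelov} S.~Arakelov, Intersection theory of divisors on an arithmetic surface, \emph{Math. USSR Izv.} 8 (1974), 1167--1180.

\bibitem{AS} S.~Armstrong and S.~Serfaty, Local laws and rigidity for Coulomb gases at any temperature, \emph{Ann. Probab.} 49 (2021), 46--121.

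\bibitem{Bargmann} V.~Bargmann, On a Hilbert space of analytic functions and an associated integral transform II, \emph{Comm. Pure Appl. Math.} 20 (1967), 1--101.

\bibitem{BBS} R.~Berman, B.~Berndtsson and J.~Sj\"ostrand, A direct approach to Bergman kernel asymptotics for positive line bundles, \emph{Ark. Mat.} 46 (2008), 197--217.

\bibitem{Bourgoin} L.~Bourgoin, Free energy of the Coulomb gas in the determinantal case on Riemann surfaces, preprint, 2025.

\bibitem{BG} T.~Branson and P.~Gilkey, The asymptotics of the Laplacian on a manifold with boundary, \emph{Comm. Partial Differential Equations} 15 (1990), 245--272.

\bibitem{dB} N.~G. de Bruijn, On some multiple integrals involving determinants, \emph{J. Indian Math. Soc.} 19 (1955), 133--151.

\bibitem{BC} S.-S. Byun and C.~Charlier, On the almost-circular symplectic induced Ginibre ensemble, arXiv:2206.06021.

\bibitem{BHWY} S.-S. Byun, H.~Hedenmalm, A.~Wennman and E.~Yoo, Free energy expansion for determinantal Coulomb gases with general external potentials, arXiv:2612.34400.

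\bibitem{BKS} S.-S. Byun, N.-G. Kang and S.-M. Seo, Partition functions of determinantal and Pfaffian Coulomb gases with radially symmetric potentials, \emph{Comm. Math. Phys.} 401 (2023), 1627--1663.

\bibitem{BYY} S.-S. Byun, M.~Yang and E.~Yoo, Free energy expansion of determinantal Coulomb gases in the quadratic fields with a point charge, arXiv:2605.29594.

\bibitem{CP} J.~Cardy and I.~Peschel, Finite-size dependence of the free energy in two-dimensional critical systems, \emph{Nuclear Phys. B} 300 (1988), 377--392.

\bibitem{Demailly} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982), 457--511.

\bibitem{Faltings} G.~Faltings, Calculus on arithmetic surfaces, \emph{Ann. of Math.} 119 (1984), 387--424.

\bibitem{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

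\bibitem{JMP} B.~Jancovici, G.~Manificat and C.~Pisani, Coulomb systems seen as critical systems: finite-size effects in two dimensions, \emph{J. Stat. Phys.} 76 (1994), 307--329.

\bibitem{JS} B.~Jancovici and L.~\v{S}amaj, Coulomb systems with ideal dielectric boundaries: free fermion point and universality, \emph{J. Stat. Phys.} 104 (2001), 753--775.

\bibitem{JT} B.~Jancovici and G.~T\'ellez, Coulomb systems seen as critical systems: ideal conductor boundaries, \emph{J. Stat. Phys.} 82 (1996), 609--632.

\bibitem{JV} K.~Johansson and F.~Viklund, Coulomb gas and the Grunsky operator on a Jordan domain with corners, arXiv:2309.00308.

\bibitem{Martin} Ph.~A. Martin, Sum rules in charged fluids, \emph{Rev. Modern Phys.} 60 (1988), 1075--1127.

\bibitem{SY} S.~Shen and J.~Yu, Geometric Zabrodin--Wiegmann conjecture for integer quantum Hall states, \emph{Comm. Math. Phys.} (2025).

\bibitem{Smith} E.~R. Smith, Effects of surface charge on the two-dimensional one-component plasma I. Single double layer structure, \emph{J. Phys. A} 15 (1982), 1271--1281.

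\bibitem{Tellez} G.~T\'ellez, Two-dimensional Coulomb systems in a disk with ideal dielectric boundaries, \emph{J. Stat. Phys.} 104 (2001), 945--970.

\bibitem{ZW} A.~Zabrodin and P.~Wiegmann, Large-$N$ expansion for the 2D Dyson gas, \emph{J. Phys. A} 39 (2006), 8933--8963.

\end{thebibliography}
\end{document}
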